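\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\emb}{\mathrm{emb}}
\newcommand{\bx}{\mathrm{box}}
\allowdisplaybreaks

\begin{document}

\title{Sharp testing criteria for multi-parameter trace inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a measure on a product of $n$ trees with a product weight, and let $I$ be the $n$-parameter Hardy operator. We study the trace inequality
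\[\|If\|_{L^p(\mu)}\le C\|f\|_{\ell^p(w)}.\]
For $p\ge 2$ and every $n$, and for $n\le 3$ and every $p>1$, we prove that it is equivalent to a testing condition on single boxes. The capacitary strong type inequality holds in the same range. In particular, we characterize the Carleson measures for the Dirichlet space on the polydisc in every dimension, and we obtain a Kerman--Sawyer type criterion for products of Riesz potentials.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge1$. For $i=1,\dots,n$, let $X_i$ be a measurable space, and let $T_i$ be a countable family of non-empty measurable subsets of $X_i$, any two of which are disjoint or nested. The dyadic cubes are the basic example. An element $\alpha$ of $T=T_1\times\dots\times T_n$ is called a \emph{box} and is identified with the subset $\alpha_1\times\dots\times\alpha_n$ of $X=X_1\times\dots\times X_n$. Given weights $w_i:T_i\to(0,\infty)$, set $w(\alpha)=\prod_i w_i(\alpha_i)$ and
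\[If(x)=\sum_{\alpha\ni x}w(\alpha)f(\alpha).\]
Fix $1<p<\infty$, and write $q=p/(p-1)$ and $\theta=q-1$. We ask which measures $\mu$ on $X$, finite on boxes, satisfy the trace inequality
\begin{equation}\label{trace}
\int_X (If)^p\,d\mu\le C\sum_{\alpha}w(\alpha)f(\alpha)^p\quad\text{for all }f\ge0.
\end{equation}
By duality, this is equivalent to the Carleson embedding
\begin{equation}\label{emb}
\sum_\alpha w(\alpha)\Big(\int_\alpha\phi\,d\mu\Big)^q\le C\int_X\phi^q\,d\mu\quad\text{for all }\phi\ge0.
\end{equation}

\begin{definition}\rm
Let $[\mu]_{\emb}$ be the best constant in \eqref{emb}, and let $[\mu]_{\bx}$ be the best constant in the \emph{box condition}
\begin{equation}\label{box}
\sum_{\alpha\subset\beta}w(\alpha)\mu(\alpha)^q\le C\mu(\beta)\quad\text{for all }\beta\in T.
\end{equation}
The capacity of a set $E\subset X$ is
\[\Capa(E)=\inf\Big\{\sum_\alpha w(\alpha)f(\alpha)^p:\ f\ge0,\ If\ge1\text{ on }E\Big\}.\]
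\end{definition}

Our results hold in the range
\begin{equation}\label{H}
p\ge2\quad\text{or}\quad n\le3.\tag{H}
\end{equation}
We write $U\lesssim W$ if $U\le CW$, and $U\asymp W$ if both $U\lesssim W$ and $W\lesssim U$. These constants depend only on $n$ and $p$, and in statements about Riesz potentials also on their orders and dimensions. They never depend on the trees, the weights or the measure.

The main result is the following criterion.

\begin{theorem}\label{thm-main}\rm
Assume \eqref{H}. Then $[\mu]_{\bx}\le[\mu]_{\emb}\lesssim[\mu]_{\bx}$, and the following are equivalent:
\begin{enumerate}
\item the trace inequality \eqref{trace};
\item the embedding \eqref{emb};
\item $\mu(E)\le C\Capa(E)$ for some $C$ and all measurable $E\subset X$;
\item the box condition \eqref{box}.
\end{enumerate}
\end{theorem}

Two special cases are of independent interest. The Dirichlet space $\mathfrak D(\mathbb D^n)$ consists of the holomorphic functions $F=\sum_k c_kz^k$ on the polydisc with
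\[\|F\|^2=\sum_k(1+k_1)\cdots(1+k_n)|c_k|^2<\infty.\]
For a dyadic interval $J\subset[0,1)$, put
\[S(J)=\{re^{2\pi it}:\ 1-|J|\le r<1,\ t\in J\}.\]
A dyadic Carleson box is a product of $n$ such sets.

\begin{theorem}\label{thm-dir}\rm
Let $n\ge1$, and let $\mu$ be a finite Borel measure on $\mathbb D^n$. Then $\mathfrak D(\mathbb D^n)$ embeds boundedly into $L^2(\mu)$ if and only if there is $C$ such that
\[\sum_{\alpha\subset\beta}\mu(\alpha)^2\le C\mu(\beta)\]
for every dyadic Carleson box $\beta$, the sum running over dyadic Carleson boxes.
\end{theorem}

Next let $\mathbb R^N=\mathbb R^{N_1}\times\dots\times\mathbb R^{N_n}$ and $0<s_ip<N_i$. The product Riesz potential of a measure $\nu$ is
\[\mathcal I\nu(y)=\int_{\mathbb R^N}\prod_{i=1}^n|x_i-y_i|^{s_i-N_i}\,d\nu(x),\]
and $\mathcal If=\mathcal I(f\,dx)$. A dyadic rectangle is a product of dyadic cubes of the $n$ factors.

\begin{theorem}\label{thm-riesz}\rm
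Assume \eqref{H}, and let $\mu$ be a Radon measure on $\mathbb R^N$. Then $\mathcal I$ is bounded from $L^p(\mathbb R^N)$ to $L^p(\mu)$ if and only if there is $C$ such that
\begin{equation}\label{KS}
\int_{\mathbb R^N}\big(\mathcal I(1_R\mu)\big)^q\,dy\le C\mu(R)
\end{equation}
for every dyadic rectangle $R$.
\end{theorem}

\begin{remark}\rm
No doubling property of $\mu$ is assumed. The product form of $w$ is essential: for general weights, Carleson's example \cite{Car} shows that \eqref{box} does not imply \eqref{emb}, already for $n=p=2$.
\end{remark}

We now recall what was known. For $n=1$ the theory is classical. Capacitary criteria go back to Maz'ya and Adams (see \cite{AH}), and to Stegenga \cite{St} for the Dirichlet space. Testing criteria are due to Kerman and Sawyer \cite{KS}, and to Arcozzi, Rochberg and Sawyer \cite{ARS} on trees.

For $n\ge2$ potentials no longer obey a maximum principle, and the problem changes character. Arcozzi, Mozolyako, Perfekt and Sarfatti \cite{AMPS} proved the capacitary criterion for $n=p=2$ and applied it to the bidisc. Arcozzi, Mozolyako, Psaromiligkos, Volberg and Zorin-Kranich \cite{AMPVZ} then showed that single boxes suffice in that case. Mozolyako, Psaromiligkos, Volberg and Zorin-Kranich \cite{MPVZ} reached $n=3$, $p=2$, by means of a \emph{surrogate maximum principle}. For product Riesz potentials there are also results under reverse doubling or bump conditions \cite{SW,TY}.

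These papers left two problems open: the case $p=2$ with $n\ge4$, and the case $p\ne2$, even with $n=2$. The note \cite{MPV} is devoted to them and shows by counterexamples why the existing proofs do not extend. To the best of our knowledge, neither problem had been solved. Theorem \ref{thm-main} solves the first in every dimension, and the second for every $p$ when $n=2$ or $3$. The case in which both $n\ge4$ and $p<2$ is not decided here.

Let us describe the strategy and the intermediate results. The base case of our argument resembles a step in the method used by Gu, Huang and Sun \cite{GHS} for nonlocal elliptic inequalities, which builds on the work of Kalton and Verbitsky \cite{KV} and of Grigor'yan and Verbitsky \cite{GV}. A quasi-metric kernel satisfies a weak maximum principle. Combined with a rearrangement inequality, this gives
\[(K_\nu1)^s\le C\,K_\nu\big((K_\nu1)^{s-1}\big),\qquad s>1,\]
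which turns a test on one function into a weighted norm inequality. On a tree, the underlying fact is that the contributions to the potential at a point are totally ordered. Hence a typical contribution has a fixed share of the potential above it.

Our kernel $\sum_{\alpha\ni x,y}w(\alpha)$ is a product of $n$ quasi-metric kernels, and the boxes through a point are only partially ordered. The rearrangement inequality then fails at individual points. We prove that it survives \emph{in probability}.

To state this, let each $T_i$ be a finite rooted tree, and let $\mu$ be carried by a finite set $\Omega$ (see Definition \ref{def-model}). Larger boxes are larger in the order $\le$. Define
\[g(\alpha)=w(\alpha)\mu(\alpha)^\theta,\qquad V(x)=\sum_{\alpha\ni x}g(\alpha),\qquad V(\alpha)=\sum_{\beta\ge\alpha}g(\beta),\]
\[\cE=\sum_\alpha g(\alpha)\mu(\alpha)=\int V\,d\mu .\]
Thus $V$ is the Wolff potential of $\mu$, and $\cE$ is its energy. Let $\pi_x$ be the probability measure on the boxes containing $x$ given by $\pi_x(\alpha)=g(\alpha)/V(x)$. For a set $\cD$ of pairs $(x,\alpha)$ with $x\in\alpha$, write
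\[\cD_x=\{\alpha:(x,\alpha)\in\cD\},\qquad \PP(\cD)=\frac1{\cE}\sum_{(x,\alpha)\in\cD}\mu(x)g(\alpha).\]

\begin{theorem}\label{thm-thin}\rm
Assume \eqref{H}. There is $\kappa=\kappa(n,p)\in(0,1]$ with the following property. If $\delta>0$ and
\[\pi_x\{\beta\in\cD_x:\ \beta\ge\alpha\}\le\delta\quad\text{for all }(x,\alpha)\in\cD,\]
then $\PP(\cD)\lesssim\delta^\kappa$.
\end{theorem}

The proof replaces a pair of incomparable boxes by their join and their meet. This is the classical device behind the correlation inequalities of \cite{FKG,AD}. The log-supermodularity required there is false for $g$, and the main step is to recover it on average. A first consequence is the surrogate maximum principle.

\begin{corollary}\label{cor-smp}\rm
Assume \eqref{H}. Then for all $\lambda>0$,
\[\sum_{\alpha:\,V(\alpha)\le\lambda}w(\alpha)\mu(\alpha)^q\lesssim\big(\lambda\mu(\Omega)\big)^{\kappa/2}\cE^{1-\kappa/2}.\]
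\end{corollary}

We also obtain the capacitary strong type inequality. In it we take $X=T$, and $x\in\alpha$ means $x\le\alpha$.

\begin{theorem}\label{thm-csi}\rm
Assume \eqref{H}, and let $T$ be a product of $n$ finite rooted trees. Then for all $f\ge0$,
\[\sum_{k\in\mathbb Z}2^{kp}\Capa\{If>2^k\}\lesssim\sum_\alpha w(\alpha)f(\alpha)^p.\]
\end{theorem}

Section \ref{sect-trees} sets up the finite model and the random boxes. Section \ref{sect-tools} collects standard tools, whose proofs are in Appendix \ref{app}. Theorem \ref{thm-thin} is proved in Section \ref{sect-thin}, and Theorem \ref{thm-csi} in Section \ref{sect-csi}. The three criteria are deduced in Section \ref{sect-main}.

\section{Potentials on products of trees}\label{sect-trees}

In a rooted tree we write $\alpha\le\beta$ if $\beta$ lies on the path from $\alpha$ to the root. Products of trees carry the product order.

\begin{definition}\label{def-model}\rm
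A \emph{finite model} with $n$ parameters consists of finite rooted trees $T_1,\dots,T_n$ with positive weights $w_i$, and a finite non-empty set $\Omega$. Each $x\in\Omega$ has a mass $\mu(x)>0$ and a position $(x_1,\dots,x_n)\in T$. Different points may have the same position. We write $x\in\alpha$ if $x_i\le\alpha_i$ for all $i$, and we set
\[\mu(\alpha)=\sum_{x\in\alpha}\mu(x),\qquad \av{F}_\alpha=\frac1{\mu(\alpha)}\int_\alpha F\,d\mu .\]
Boxes of mass zero are omitted from all sums that involve averages.
\end{definition}

\begin{lemma}\label{lem-reduce}\rm
If $[\mu]_{\emb}\le C[\mu]_{\bx}$ for all finite models, then the same holds in the general setting.
\end{lemma}

\begin{proof}
By monotone convergence we may assume that the families $T_i$ are finite. Distinct products of maximal elements are disjoint, so each can be treated separately. Then each $T_i$ is a rooted tree under inclusion. Give a point the position whose $i$-th entry is the smallest member of $T_i$ containing its $i$-th coordinate. Let $\Omega$ be the set of positions that receive positive mass. Averaging $\phi$ over the points with a given position preserves the left side of \eqref{emb} and does not increase the right side. None of these reductions increases the box constant.
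\end{proof}

In a finite model, choose a random triple $(x,A,B)$ as follows. The point $x$ has law $V\mu/\cE$. Given $x$, the boxes $A$ and $B$ are independent with law $\pi_x$. Thus
\begin{equation}\label{law}
\PP\{(x,A,B)=(y,\alpha,\beta)\}=\frac{\mu(y)V(y)\pi_y(\alpha)\pi_y(\beta)}{\cE}.
\end{equation}
The probability that $(x,A)\in\cD$ is the number $\PP(\cD)$ defined in the Introduction.

Let $\{1,\dots,n\}=P\sqcup Q$ with $P$ and $Q$ non-empty. Write $T=T_P\times T_Q$ and $\alpha=(\alpha_P,\alpha_Q)$, and denote the marginals of $\pi_x$ by
\[\sigma_P(x,a)=\pi_x\{\alpha:\alpha_P=a\},\qquad \sigma_Q(x,b)=\pi_x\{\alpha:\alpha_Q=b\}.\]
For $a\in T_P$, the \emph{slice} $\Omega_a=\{x:x_P\le a\}$, if non-empty, is a finite model over $T_Q$ with positions $x_Q$.

\begin{lemma}\label{lem-random}\rm
The following hold in every finite model.
\begin{enumerate}
\item Given $A=\alpha$, the point $x$ has law $\mu|_\alpha/\mu(\alpha)$. In particular, for $F(x,\alpha)\ge0$ and $\tau>0$,
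\[\PP\{F(x,A)>\tau^{-1}\av{F(\cdot,A)}_A\}\le\tau .\]
\item Given $A_P=a$, the pair $(x,A_Q)$ has the law of the random pair of the slice $\Omega_a$. The measure $\pi_x$ of that slice is $b\mapsto\pi_x(a,b)/\sigma_P(x,a)$.
\item Suppose $\alpha_P\le\beta_P$ and $\beta_Q\le\alpha_Q$. Put $u=(\beta_P,\alpha_Q)$ and $v=(\alpha_P,\beta_Q)$. A point lies in both $\alpha$ and $\beta$ if and only if it lies in $v$. If $\mu(v)>0$, then
\begin{equation}\label{exchange}
\frac{g(u)g(v)}{g(\alpha)g(\beta)}=\varrho^{\,\theta},\qquad\text{where }\ \varrho=\frac{\mu(u)\mu(v)}{\mu(\alpha)\mu(\beta)}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(x,A)$ takes the value $(y,\alpha)$, where $y\in\alpha$, with probability $\mu(y)g(\alpha)/\cE$. Together with Markov's inequality, this gives (1). It also gives (2), because the function $g$ of the slice is a constant multiple of $g(a,\cdot)$. Finally, (3) follows from $w(u)w(v)=w(\alpha)w(\beta)$.
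\end{proof}

\section{Potential theoretic tools}\label{sect-tools}

The facts in this section are known or routine. The first is the discrete form of the rearrangement principle of \cite[Lemma 2.1]{GV} and \cite[Section 3]{GHS}.

\begin{lemma}\label{lem-rearr}\rm
Let $\pi$ be a measure on a finite set with a total preorder $\succeq$. If a subset $D$ satisfies $\pi\{\beta\in D:\beta\succeq\alpha\}\le\delta$ for all $\alpha\in D$, then $\pi(D)\le\delta$.
\end{lemma}

The second is the dyadic Carleson embedding theorem.

\begin{lemma}\label{lem-carleson}\rm
Consider a finite model with one parameter. Suppose that $c\ge0$ satisfies $\sum_{b'\le b}c(b')\le\mu(b)$ for all vertices $b$. Then for $r>1$ and $\psi\ge0$,
\[\sum_b c(b)\av{\psi}_b^r\le\Big(\frac r{r-1}\Big)^r\int\psi^r\,d\mu .\]
\end{lemma}

The next two lemmas provide the functions and measures on which we test. A superscript indicates the measure whose potential is taken.

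\begin{lemma}\label{lem-extremal}\rm
In a finite model, let $\Lambda=[\mu]_{\emb}$. There is $\phi>0$ on $\Omega$ such that $\nu=\phi\mu$ satisfies
\begin{equation}\label{EL}
V^\nu(x)=\Lambda\phi(x)^\theta\quad\text{for all }x\in\Omega.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem-equil}\rm
Let $E$ be a non-empty subset of a product of finite rooted trees. There is a measure $\mu$ on $E$, called its equilibrium measure, such that $V^\mu=1$ on the support of $\mu$. Its total mass $|\mu|$ and its energy both equal $\Capa(E)$.
\end{lemma}

Finally, Wolff's inequality (\cite{HW}, \cite[Section 4.5]{AH}) is the case $n=1$ of the following statement. We write $\ell(J)$ for the side length of a cube.

\begin{lemma}\label{lem-wolff}\rm
Let $0<s_ip<N_i$. For a dyadic rectangle $R=\prod_iJ_i$, put $w(R)=\prod_i\ell(J_i)^{(s_ip-N_i)\theta}$. Then for every Radon measure $\nu$ on $\mathbb R^N$,
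\[\int_{\mathbb R^N}(\mathcal I\nu)^q\,dy\asymp\sum_Rw(R)\nu(R)^q .\]
\end{lemma}

\section{Proof of Theorem \ref{thm-thin}}\label{sect-thin}

We introduce the order one coordinate at a time. Write $\beta\ge_k\alpha$ if $\beta_i\ge\alpha_i$ for all $i\le k$. Call $\cD$ \emph{$(\delta,k)$-thin} if
\[\pi_x\{\beta\in\cD_x:\beta\ge_k\alpha\}\le\delta\quad\text{for all }(x,\alpha)\in\cD.\]
Let $\mathrm R(n,k)$ be the following statement: there are $C_0\ge1$ and $\kappa\in(0,1]$, depending only on $n$ and $p$, such that $\PP(\cD)\le C_0\delta^\kappa$ for every $(\delta,k)$-thin set in every finite model with $n$ parameters. Theorem \ref{thm-thin} is $\mathrm R(n,n)$.

The statement $\mathrm R(n,k)$ implies that, for an \emph{arbitrary} set $\cD$ and every $\varepsilon>0$,
\begin{equation}\label{typical}
\PP\big\{A\in\cD_x,\ \pi_x\{\beta\in\cD_x:\beta\ge_kA\}\le\varepsilon\big\}\le C_0\varepsilon^\kappa .
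\end{equation}
Indeed, the pairs in this event form an $(\varepsilon,k)$-thin set.

\begin{proof}[Proof of Theorem \ref{thm-thin}]
The relation $\ge_1$ is a total preorder on the boxes containing a given point. Hence Lemma \ref{lem-rearr}, applied to each $\pi_x$, gives $\mathrm R(n,1)$.

We argue by induction on $n$ and then on $k$. Note that \eqref{H} remains true when $n$ decreases. Assume $\mathrm R(m,m)$ for all $m<n$, and $\mathrm R(n,k)$ for some $1\le k<n$, with common constants $C_0$ and $\kappa$. Let $\cD$ be $(\delta,k+1)$-thin, with $\eta=\PP(\cD)>0$. We have to show that $\delta\gtrsim\eta^L$ for some $L=L(n,p)\ge1$.

\textbf{Step 1.} Choice of a partition. Put $\varepsilon_1=(\eta/(2C_0))^{1/\kappa}$. By \eqref{typical} and by thinness, respectively,
\[\PP\{A,B\in\cD_x,\ B\ge_kA\}\ge\varepsilon_1\eta/2,\qquad \PP\{A,B\in\cD_x,\ B\ge_{k+1}A\}\le\delta .\]
If $\delta>\varepsilon_1\eta/4$ we are done, so assume the opposite. For each $i$, the vertices $A_i$ and $B_i$ are comparable, since both lie above $x_i$. Hence there is a partition $P\sqcup Q$, with $\{1,\dots,k\}\subset P$ and $k+1\in Q$, for which the event
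\[\mathsf E=\{B\in\cD_x,\ A_P\le B_P,\ B_Q\le A_Q\}\]
has probability at least $2^{-n-2}\varepsilon_1\eta=:10\tau$.

\textbf{Step 2.} Sums along slices. For $x\in\alpha$ define
\begin{align*}
\Psi_1(x,\alpha)&=\pi_x\{\gamma:\ \gamma_P=\alpha_P,\ \gamma_Q\ge\alpha_Q\},\\
\Psi_2(x,\alpha)&=1_{\cD}(x,\alpha)\,\pi_x\{\gamma\in\cD_x:\ \gamma_Q=\alpha_Q,\ \gamma_P\ge\alpha_P\},
\end{align*}
and let both vanish for $x\notin\alpha$. We claim that for all $x\in\Omega$, $a\in T_P$ and $b\in T_Q$,
\begin{equation}\label{sums}
\sum_{\alpha:\,\alpha_Q=b}\Psi_1(x,\alpha)\le1,\qquad \sum_{\beta:\,\beta_P=a}\Psi_2(x,\beta)\le\delta .
\end{equation}
In each sum, the sets whose $\pi_x$-measures are added are pairwise disjoint. This proves the first bound. For the second, we may assume that some $\beta\in\cD_x$ has $\beta_P=a$. Among these, choose $\beta^*$ with the smallest $(k+1)$-st coordinate. Every $\gamma$ counted in the sum belongs to $\cD_x$ and satisfies $\gamma_P\ge\beta^*_P$ and $\gamma_{k+1}\ge\beta^*_{k+1}$. Thus $\gamma\ge_{k+1}\beta^*$, and thinness gives the bound.

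\textbf{Step 3.} Removal of exceptional events. We define two auxiliary functions. If $\theta\le1$, let $F_j=\Psi_j$ for $j=1,2$. If $\theta>1$, then $p<2$, so $n\le3$ by \eqref{H}, and one of $P,Q$ is a singleton. In this case let $r=\theta/(\theta-1)$ and
\[F_j(x,\alpha)=\big(h_j(x)\pi_x(\alpha)\big)^{1/r}\,\Psi_j(x,\alpha)^{1/\theta},\]
where $(h_1,h_2)=(1,V)$ if $|Q|=1$, and $(h_1,h_2)=(V,1)$ otherwise.

Put $\varepsilon=(\tau/C_0)^{1/\kappa}$. Each of the following five events has probability at most $\tau$:
\begin{enumerate}
\item[(a)] $\pi_x(A_P,B_Q)>\tau^{-1}\sigma_P(x,A_P)\,\sigma_Q(x,B_Q)$;
\item[(b)] $\Psi_1(x,A)\le\varepsilon\,\sigma_P(x,A_P)$;
\item[(c)] $B\in\cD_x$ and $\Psi_2(x,B)\le\varepsilon\,\sigma_Q(x,B_Q)$;
\item[(d)] $F_1(x,A)>\tau^{-1}\av{F_1(\cdot,A)}_A$;
\item[(e)] $F_2(x,B)>\tau^{-1}\av{F_2(\cdot,B)}_B$.
\end{enumerate}
For (a), note that given $x$, the box $(A_P,B_Q)$ has law $\sigma_P\otimes\sigma_Q$. So the ratio of $\pi_x(A_P,B_Q)$ to $\sigma_P(x,A_P)\sigma_Q(x,B_Q)$ has mean one, and Markov's inequality applies. For (b), condition on $A_P$ and use Lemma \ref{lem-random}(2). Then apply \eqref{typical} in the slice, which has $|Q|<n$ parameters, to the set of all pairs. For (c), condition on $B_Q$ and apply \eqref{typical} in the corresponding slice to the pairs coming from $\cD$. For (d) and (e), use Lemma \ref{lem-random}(1).

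Let $\mathsf G$ be the part of $\mathsf E$ on which none of these events occurs. Then $\PP(\mathsf G)\ge5\tau$.

For a box $u=(a,b)$, set
\[\mathcal A(u)=\{\alpha:\alpha_P\le a,\ \alpha_Q=b\},\qquad \mathcal B(u)=\{\beta:\beta_P=a,\ \beta_Q\le b\}.\]
In the sums below, $\alpha$ runs over $\mathcal A(u)$ and $\beta$ over $\mathcal B(u)$. The box $v$ and the number $\varrho$ are as in Lemma \ref{lem-random}(3), and only terms with $\mu(v)>0$ are relevant. By \eqref{law},
\begin{equation}\label{start}
5\tau\cE\le\sum_u\sum_{\alpha,\beta}\int_v1_{\mathsf G}(x,\alpha,\beta)\,\pi_x(\alpha)\pi_x(\beta)V(x)\,d\mu(x).
\end{equation}
Since (a), (b) and (c) fail on $\mathsf G$, every triple in $\mathsf G$ satisfies
\begin{equation}\label{meet}
\pi_x(v)\le\tau^{-1}\varepsilon^{-2}\,\Psi_1(x,\alpha)\Psi_2(x,\beta).
\end{equation}
We write $K=\tau^{-3}\varepsilon^{-2}$.

\textbf{Step 4.} The case $\theta\le1$. By \eqref{exchange},
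\[\pi_x(\alpha)\pi_x(\beta)V(x)=\varrho^{-\theta}g(u)\pi_x(v)\le(1+\varrho^{-1})\,g(u)\pi_x(v).\]
By \eqref{meet} and \eqref{sums}, the term $1$ contributes to \eqref{start} at most
\[K\sum_ug(u)\int_u\sum_{\alpha,\beta}\Psi_1(x,\alpha)\Psi_2(x,\beta)\,d\mu(x)\le K\delta\sum_ug(u)\mu(u)=K\delta\cE .\]
For the term $\varrho^{-1}$, use also that (d) and (e) fail. This gives
\[\pi_x(v)\le K\av{\Psi_1(\cdot,\alpha)}_\alpha\av{\Psi_2(\cdot,\beta)}_\beta\quad\text{on }\mathsf G .\]
As $\varrho^{-1}\mu(v)=\mu(\alpha)\mu(\beta)/\mu(u)$, the contribution is at most
\[K\sum_u\frac{g(u)}{\mu(u)}\Big(\int_u\sum_\alpha\Psi_1(\cdot,\alpha)\,d\mu\Big)\Big(\int_u\sum_\beta\Psi_2(\cdot,\beta)\,d\mu\Big)\le K\delta\cE,\]
again by \eqref{sums}. Therefore
\begin{equation}\label{end1}
5\tau\le2K\delta .
\end{equation}

\textbf{Step 5.} The case $\theta>1$. By \eqref{exchange}, \eqref{meet}, the identity $h_1h_2=V$, and the failure of (d) and (e), we have on $\mathsf G$
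\begin{align*}
\varrho\,\pi_x(\alpha)\pi_x(\beta)V(x)&=g(u)^{1/\theta}\pi_x(v)^{1/\theta}\big(\pi_x(\alpha)\pi_x(\beta)V(x)\big)^{1/r}\\
&\le Kg(u)^{1/\theta}\av{F_1(\cdot,\alpha)}_\alpha\av{F_2(\cdot,\beta)}_\beta .
\end{align*}
Using $\varrho^{-1}\mu(v)=\mu(\alpha)\mu(\beta)/\mu(u)$ once more, we obtain from \eqref{start}
\[5\tau\cE\le K\sum_u\mu(u)g(u)^{1/\theta}\Big\langle\sum_\alpha F_1(\cdot,\alpha)\Big\rangle_u\Big\langle\sum_\beta F_2(\cdot,\beta)\Big\rangle_u .\]
For $u=(a,b)$, H\"older's inequality and \eqref{sums} give
\[\sum_\alpha F_1(\cdot,\alpha)\le\big(h_1\sigma_Q(\cdot,b)\big)^{1/r},\qquad \sum_\beta F_2(\cdot,\beta)\le\delta^{1/\theta}\big(h_2\sigma_P(\cdot,a)\big)^{1/r}.\]
Applying H\"older's inequality in $u$, we get $5\tau\cE\le K\delta^{1/\theta}\cE^{1/\theta}S^{1/r}$, where
\[S=\sum_{u=(a,b)}\mu(u)\,\big\langle(h_1\sigma_Q(\cdot,b))^{1/r}\big\rangle_u^r\,\big\langle(h_2\sigma_P(\cdot,a))^{1/r}\big\rangle_u^r .\]

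We claim that $S\le\theta^r\cE$. Suppose that $|Q|=1$, so that $h_1=1$ and $h_2=V$. Fix $a$ and put
\[c(b)=\int_{(a,b)}\sigma_Q(\cdot,b)\,d\mu .\]
By Jensen's inequality, $\mu(u)\av{\sigma_Q(\cdot,b)^{1/r}}_u^r\le c(b)$. Since $\sigma_Q(x,\cdot)$ is a probability measure, we have $\sum_{b'\le b}c(b')\le\mu(a,b)$. The slice $\Omega_a$ has one parameter. So Lemma \ref{lem-carleson} bounds the sum over $b$ by
\[\theta^r\int V\sigma_P(\cdot,a)\,d\mu .\]
Summing over $a$ proves the claim. If $|Q|>1$, then $|P|=1$, and the same argument applies with $P$ and $Q$ interchanged. Therefore
\begin{equation}\label{end2}
5\tau\le\theta K\delta^{1/\theta}.
\end{equation}

Finally, $\tau\asymp\eta^{1+1/\kappa}$ and $K\asymp\tau^{-3-2/\kappa}$. Each of \eqref{end1} and \eqref{end2} thus gives $\delta\gtrsim\eta^L$. This proves $\mathrm R(n,k+1)$ and completes the induction.
\end{proof}

\begin{remark}\rm
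The restriction $n\le3$ for $p<2$ enters only through the bound for $S$, where one side of the partition must be a single tree.
\end{remark}

Taking $k=n$ in \eqref{typical}, with $\cD$ the set of all pairs, we record that
\begin{equation}\label{share}
\PP\{V(A)\le\varepsilon V(x)\}\lesssim\varepsilon^\kappa\quad\text{for all }\varepsilon>0.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor-smp}]
Put $t=(\lambda\mu(\Omega)/\cE)^{1/2}$. We may assume that $t\le1$. The sum in question equals $\cE\,\PP\{V(A)\le\lambda\}$. If $V(A)\le\lambda$, then either $V(x)\le\lambda/t$ or $V(A)\le tV(x)$. The first event has probability at most $\lambda\mu(\Omega)/(t\cE)=t$. The second has probability $\lesssim t^\kappa$ by \eqref{share}.
\end{proof}

\section{Proof of Theorem \ref{thm-csi}}\label{sect-csi}

As in \cite{AMPS}, the point is that equilibrium measures with very different masses are almost orthogonal. For an equilibrium measure $\mu$, put
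\[e_\mu(\alpha)=|\mu|^{-1/q}\mu(\alpha).\]
By Lemma \ref{lem-equil}, this is a unit vector of $\ell^q(w)$, whose norm we denote by $\|\cdot\|$.

\begin{lemma}\label{lem-orth}\rm
Assume \eqref{H}. There is $c=c(n,p)>0$ such that any equilibrium measures $\mu,\rho$ with $|\rho|=M^q|\mu|$ and $M\ge1$ satisfy $\|\min(e_\mu,e_\rho)\|\lesssim M^{-c}$.
\end{lemma}

\begin{proof}
Let $D=\{\alpha:\rho(\alpha)\ge\sqrt M\mu(\alpha)>0\}$. Outside $D$ we have $\min(e_\mu,e_\rho)\le M^{-1/2}e_\mu$. A box $\alpha\in D$ contains a point of the support of $\rho$, so $V^\rho(\alpha)\le1$. Hence
\[\sum_{\beta\in D,\ \beta\ge\alpha}w(\beta)\mu(\beta)^\theta\le M^{-\theta/2}V^\rho(\alpha)\le M^{-\theta/2}.\]
Since $V^\mu=1$ on the support of $\mu$, Theorem \ref{thm-thin} applies to $\mu$ and the pairs $(x,\alpha)$ with $\alpha\in D$, with $\delta=M^{-\theta/2}$. It gives $\|1_De_\mu\|^q\lesssim M^{-\theta\kappa/2}$.
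\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-csi}]
Let $E_k=\{If>2^k\}$. For each $j\in\mathbb Z$, let $k(j)$ be the largest $k$ with $2^{-j-1}<\Capa(E_k)\le2^{-j}$, if there is one. Only finitely many $j$ occur. Let $\mu_j$ be the equilibrium measure of $E_{k(j)}$. Summing geometric series, we get
\[\sum_k2^{kp}\Capa(E_k)\lesssim\sum_j2^{k(j)p}|\mu_j|=:S.\]

Put $\nu=\sum_j2^{k(j)(p-1)}\mu_j$ and $t_j=2^{k(j)(p-1)}|\mu_j|^{1/q}$. As a function on boxes, $\nu=\sum_jt_je_{\mu_j}$, and $\sum_jt_j^q=S$. Partition the boxes into sets $D_l$ such that $e_{\mu_l}=\max_je_{\mu_j}$ on $D_l$. By Lemma \ref{lem-orth}, $\|1_{D_l}e_{\mu_j}\|\lesssim2^{-c|j-l|/q}$. Young's convolution inequality gives
\[\|\nu\|^q=\sum_l\|1_{D_l}\nu\|^q\lesssim\sum_l\Big(\sum_jt_j2^{-c|j-l|/q}\Big)^q\lesssim S .\]
Since $If>2^{k(j)}$ on the support of $\mu_j$,
\[S\le\int If\,d\nu=\sum_\alpha w(\alpha)f(\alpha)\nu(\alpha)\lesssim\Big(\sum_\alpha w(\alpha)f(\alpha)^p\Big)^{1/p}S^{1/q}.\]
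As $S$ is finite, the theorem follows.
\end{proof}

\section{Proofs of Theorem \ref{thm-main}, Theorem \ref{thm-dir} and Theorem \ref{thm-riesz}}\label{sect-main}

For $p=2$, the box criterion was derived from a surrogate maximum principle in \cite{AMPVZ,MPVZ}. We use the extremal function of Lemma \ref{lem-extremal}, which allows any $p$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Conditions (1) and (2) are dual to each other, and (1) implies (3) by the definition of capacity. Taking $\phi=1_\beta$ in \eqref{emb} shows that $[\mu]_{\bx}\le[\mu]_{\emb}$.

``(3)$\implies$(4)'': Fix a box $\beta$ and a finite family of boxes contained in it. Let $f(\alpha)=\mu(\alpha)^\theta$ on this family and $f=0$ elsewhere. Put
\[S=\sum_\alpha w(\alpha)f(\alpha)^p=\int_\beta If\,d\mu .\]
By (3), $\mu\{If>t\}\le Ct^{-p}S$. Hence
\[S\le\int_0^\infty\min\{\mu(\beta),Ct^{-p}S\}\,dt=q\,\mu(\beta)^{1/q}(CS)^{1/p}.\]
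Thus $S\lesssim C^\theta\mu(\beta)$, and \eqref{box} follows by exhaustion.

``(4)$\implies$(2)'': We prove that $[\mu]_{\emb}\lesssim[\mu]_{\bx}$. By Lemma \ref{lem-reduce} we may work in a finite model. Take $\Lambda$, $\phi$ and $\nu=\phi\mu$ from Lemma \ref{lem-extremal}. In the rest of this proof, $g$, $V$, $\cE$ and the random triple refer to $\nu$, while averages are taken with respect to $\mu$.

By \eqref{share}, there is $\varepsilon_1=\varepsilon_1(n,p)>0$ such that $V(A)>\varepsilon_1V(x)$ with probability at least $1/2$. Given $(x,A)$, the probability that $B\ge A$ is $V(A)/V(x)$. Therefore
\[\PP\{A\le B\}\ge\varepsilon_1/2=:3\tau .\]
Use \eqref{share} again to choose $\varepsilon_2=\varepsilon_2(n,p)>0$ with $\PP\{V(B)\le\varepsilon_2V(x)\}\le\tau$. For every box $\alpha$,
\[\nu\{x\in\alpha:\phi(x)<\tau\av{\phi}_\alpha\}\le\tau\av{\phi}_\alpha\mu(\alpha)=\tau\nu(\alpha).\]
By Lemma \ref{lem-random}(1), it follows that the event
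\[\mathsf G=\{A\le B,\quad \phi(x)\ge\tau\av{\phi}_A,\quad V(B)>\varepsilon_2V(x)\}\]
has probability at least $\tau$.

Let $(x,\alpha,\beta)\in\mathsf G$. By \eqref{EL},
\[\frac{g(\alpha)}{V(x)}=\frac{w(\alpha)\mu(\alpha)^\theta\av{\phi}_\alpha^\theta}{\Lambda\phi(x)^\theta}\le\frac{w(\alpha)\mu(\alpha)^\theta}{\tau^\theta\Lambda}.\]
Moreover, every $y\in\beta$ satisfies
\[\Lambda\phi(y)^\theta=V(y)\ge V(\beta)>\varepsilon_2\Lambda\phi(x)^\theta .\]
Averaging over $y$ gives $\phi(x)\le\varepsilon_2^{-1/\theta}\av{\phi}_\beta$. Inserting these two bounds into \eqref{law}, we find
\begin{align*}
\tau\cE&\le\sum_\beta g(\beta)\sum_{\alpha\le\beta}\int_\alpha1_{\mathsf G}(x,\alpha,\beta)\,\frac{g(\alpha)}{V(x)}\,\phi(x)\,d\mu(x)\\
&\lesssim\frac1\Lambda\sum_\beta g(\beta)\av{\phi}_\beta\sum_{\alpha\le\beta}w(\alpha)\mu(\alpha)^q\\
&\le\frac{[\mu]_{\bx}}\Lambda\sum_\beta g(\beta)\nu(\beta)=\frac{[\mu]_{\bx}}{\Lambda}\,\cE .
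\end{align*}
Hence $\Lambda\lesssim[\mu]_{\bx}$.
\end{proof}

The passage from the polydisc to trees is standard (cf. \cite{AMPS}). We include it in the form that we need.

\begin{proof}[Proof of Theorem \ref{thm-dir}]
For $M\ge1$, the function
\[k(z,\zeta)=\prod_{i=1}^n\Big(M+\log\frac1{1-z_i\bar\zeta_i}\Big)\]
is the reproducing kernel of $\mathfrak D(\mathbb D^n)$ for an equivalent norm. Each factor has imaginary part at most $\pi/2$ in modulus and real part at least $M-\log2$. Fix $M=M(n)$ so large that each factor has argument at most $\pi/(3n)$ in modulus. Then
\[\operatorname{Re}k(z,\zeta)\asymp|k(z,\zeta)|\asymp\prod_iL(z_i,\zeta_i),\qquad L(z,\zeta)=1+\log\frac2{|1-z\bar\zeta|}.\]
By duality, the embedding into $L^2(\mu)$ is bounded if and only if
\[\iint k(z,\zeta)\overline{\phi(z)}\phi(\zeta)\,d\mu(z)\,d\mu(\zeta)\le C\int|\phi|^2\,d\mu\]
for all bounded $\phi$ with compact support. By the comparison above, this holds if and only if
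\begin{equation}\label{Lform}
\iint\prod_iL(z_i,\zeta_i)\,\phi(z)\phi(\zeta)\,d\mu(z)\,d\mu(\zeta)\le C'\int\phi^2\,d\mu\quad\text{for all }\phi\ge0.
\end{equation}

For $z,\zeta\in\mathbb D$, let $m(z,\zeta)$ be the number of sets $S(J)$ containing both points. Let $m^*(z,\zeta)$ be the number of $j\ge0$ such that $z\in S(J)$ and $\zeta\in S(J')$ for some intervals $J,J'$ of length $2^{-j}$ that are equal or adjacent modulo $1$.

If $z,\zeta\in S(J)$, then $|1-z\bar\zeta|\le(2+2\pi)|J|$. Conversely, suppose that $j\ge1$ and $|1-z\bar\zeta|\le2^{-j}$. Then $|z|,|\zeta|\ge1-2^{-j}$, and the arguments of $z$ and $\zeta$ differ by at most $2^{-j}\pi/2$. Consequently $m\lesssim L\lesssim m^*$.

For any measure $\nu$ on $\mathbb D^n$, we have
\[\iint\prod_im(z_i,\zeta_i)\,d\nu\,d\nu=\sum_\alpha\nu(\alpha)^2,\qquad \iint\prod_im^*(z_i,\zeta_i)\,d\nu\,d\nu\le3^n\sum_\alpha\nu(\alpha)^2.\]
The second relation holds because each box has at most $3^n$ neighbours, counting itself. Taking $\nu=\phi\mu$, we see that \eqref{Lform} is equivalent to \eqref{emb} for the dyadic Carleson boxes, with $q=2$ and $w\equiv1$. Now apply Theorem \ref{thm-main}.
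\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-riesz}]
By duality, $\mathcal I$ is bounded from $L^p(\mathbb R^N)$ to $L^p(\mu)$ if and only if
\begin{equation}\label{dualR}
\int\big(\mathcal I(\phi\mu)\big)^q\,dy\le C\int\phi^q\,d\mu\quad\text{for all }\phi\ge0.
\end{equation}
Taking $\phi=1_R$ gives \eqref{KS}. Conversely, \eqref{KS} and Lemma \ref{lem-wolff}, applied to $1_R\mu$, give the box condition \eqref{box} for the weight of that lemma. Theorem \ref{thm-main} yields \eqref{emb}. By Lemma \ref{lem-wolff} again, this is \eqref{dualR}.
\end{proof}

\appendix
\section{Proofs of the lemmas in Section \ref{sect-tools}}\label{app}

These arguments are standard and are included for convenience.

\begin{proof}[Proof of Lemma \ref{lem-rearr}]
If $D$ is non-empty, apply the hypothesis to a least element of $D$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-carleson}]
Let $\psi^*(x)=\max_{b\ni x}\av{\psi}_b$. For $t>0$, the maximal vertices with $\av{\psi}_b>t$ correspond to disjoint subsets of $\{\psi^*>t\}$. Hence
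\[\sum_{b:\,\av{\psi}_b>t}c(b)\le\mu\{\psi^*>t\}.\]
Integrate against $rt^{r-1}dt$ and apply Doob's maximal inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-extremal}]
By compactness, there is $\phi\ge0$, not identically zero, for which \eqref{emb} is an equality with constant $\Lambda$. It maximizes
\[\sum_\alpha w(\alpha)\Big(\int_\alpha\phi\,d\mu\Big)^q-\Lambda\int\phi^q\,d\mu\]
over all non-negative functions. Differentiating in $\phi(x)$ gives $V^\nu(x)\le\Lambda\phi(x)^\theta$, with equality if $\phi(x)>0$. The box formed by the roots contains every point, so $V^\nu(x)>0$. Thus $\phi>0$ everywhere.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-equil}]
Minimize $\frac1p\sum_\alpha w(\alpha)|f(\alpha)|^p$ under the finitely many linear constraints $If(x)\ge1$, $x\in E$. Let $\mu(x)\ge0$ be the Lagrange multipliers. The minimizer is $f(\alpha)=\mu(\alpha)^\theta$, and $V^\mu(x)=If(x)=1$ whenever $\mu(x)>0$. Therefore
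\[\Capa(E)=\sum_\alpha w(\alpha)\mu(\alpha)^q=\int V^\mu\,d\mu=|\mu|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-wolff}]
We use induction on $n$, starting from Wolff's inequality. By monotone convergence, that inequality also holds for increasing limits of finite measures. Write $y=(y_1,y')$, and let $k'$ be the kernel of the product potential $\mathcal I'$ in the last $n-1$ variables. For fixed $y'$, the function $\mathcal I\nu(\cdot,y')$ is the Riesz potential of the measure
\[E\mapsto\int1_E(x_1)\,k'(x',y')\,d\nu(x).\]
Wolff's inequality and Tonelli's theorem give
\[\int(\mathcal I\nu)^q\,dy\asymp\sum_J\ell(J)^{(s_1p-N_1)\theta}\int(\mathcal I'\nu_J)^q\,dy',\]
where $J$ runs over the dyadic cubes of $\mathbb R^{N_1}$ and $\nu_J=\nu(J\times\cdot)$. Apply the induction hypothesis to each $\nu_J$.
\end{proof}

\end{document}
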